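# Level-rank duality for the finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trinh and Xue conjectured that the intersection of a Φ_e- and a Φ_m-Harish-Chandra series is a union of blocks of two cyclotomic Hecke algebras, that these blocks match, and that their highest weight covers are derived equivalent. We prove this for all finite classical groups and all e, m, with the last statement in its graded form. The blocks are matched using the moving vectors of Li and Qi. Type D requires an equivariant level-rank duality, which we deduce from a rigidity theorem for weighted KLR algebras.

## 1. Introduction

The unipotent characters of a finite reductive group G are partitioned into Φ_e-Harish-Chandra series [BMM]. Each series is parametrised by the irreducible characters of a cyclotomic Hecke algebra [BM]. Fix primitive roots of unity ζ_e and ζ_m. Let 𝓔 be a Φ_e-series with algebra H(x), and let 𝓜 be a Φ_m-series with algebra H′(x).

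**Conjecture** (Trinh–Xue [TX1, Conjecture 1]).

- **(I)** 𝓔 ∩ 𝓜 is a union of blocks of H(ζ_m), and a union of blocks of H′(ζ_e).
- **(II)** These two partitions of 𝓔 ∩ 𝓜 coincide.
- **(III)** For matching blocks, the bijection of characters comes from a derived equivalence of highest weight covers.

The intended covers are blocks of category 𝒪 for rational Cherednik algebras.

**Previous results.** For coprime e and m, Trinh and Xue proved (I) and (II) for GL_n and GU_n, and (III) for GL_n [TX1]. The last uses the level-rank duality conjectured by Chuang and Miyachi and proved in [SVV, RSVV]. They left non-coprime pairs and types B, C, D for future work, predicting that these too would be governed by Uglov's bijection [TX1, TX2]. Chlouveraki and Malle proved (I) and (II) for the exceptional groups, apart from E_8 when one of the integers is 3, 4 or 6 [CM].

**Theorem A.** *Let G be of type A, ²A, B, C, D or ²D, and let e, m be arbitrary. Then (I) and (II) hold. For matching blocks 𝔟 and 𝔠, the blocks 𝒪_𝔟 and 𝒪_𝔠, with the parameters of §2.3, are standard Koszul, and there is a triangulated equivalence*

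$$K:D^b(\operatorname{gr}\mathcal O_{\mathfrak b})\to D^b(\operatorname{gr}\mathcal O_{\mathfrak c}),\qquad K\langle1\rangle\cong\langle-1\rangle[1]K,\qquad K\Delta(\rho)\cong\Delta(\rho).$$

Together with [CM], this leaves (I) and (II) open only for those cases in E_8. Two points about (III) should be made explicit.

- The equivalence is between graded categories, as it is in [RSVV]. This is unavoidable. For GL_3 and (e,m) = (1,3), the two covers have non-isomorphic centres, ℂ[y,z]/(y,z)² and ℂ[y]/(y³).
- A degenerate symbol of type D labels two *twin* characters of equal degree. The functor K matches each pair of twins with itself, and we label the twins accordingly for the given e, m. The parametrisations in [CM] allow this choice. We do not determine the matching of twins for a labelling prescribed in advance.

**Method.** Li and Qi [LQ] record *where* the elementary moves from an abacus to its core take place, and not only how many there are. Applied to hooks and cohooks, this gives a description of the blocks that is symmetric in e and m. It also reduces (III) to known level-rank duality, except for the blocks of type D that are stable under exchanging the two rows of a symbol. For those blocks we prove that level-rank duality can be chosen equivariantly (Theorem B). Connections between moving vectors and level-rank duality for affine Lie algebras are studied in [HHLQ].

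If e = m, both specialised algebras are semisimple and there is nothing to prove. We assume e ≠ m and work over ℂ.

## 2. Moving vectors and blocks

### 2.1. The dictionary

Let Γ be the multiplicative group of monomials ⟨x⟩ in type A, ⟨−x⟩ in type ²A, and {±x^k} in the other types. In the last case let σ be multiplication by −1. In types A and ²A, ignore σ.

Let u be the generator of positive degree of the kernel of the evaluation Γ → ℂ^× at x = ζ_e. Define v likewise from ζ_m. Then u ≠ v. In types B, C, D, ²D we have u = x^e for odd e, and u = −x^{e/2} for even e.

An *abacus* is a subset X ⊂ Γ containing all monomials of sufficiently small degree and none of sufficiently large degree. Its elements are *beads*, and the other monomials are *gaps*. The *u-runners* are the ℓ cosets of ⟨u⟩. A *u-move* takes a bead z to a gap z/u.

Performing all possible u-moves gives the *u-core* κ. The number n of moves is the *weight*. The partitions displayed on the runners form the *u-quotient*.

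In this notation, the results of [BMM, §3], [BM, §2] and [Mal] read as follows.

- **Characters.** In types A and ²A, unipotent characters correspond to the abaci of partitions of a fixed size and charge. In the other types, the two signs give the two rows of a symbol, normalised to have total charge 1 (types B, C) or 0 (types D, ²D). Characters correspond to orbits {X, σX} of the appropriate rank and defect. A σ-fixed abacus labels two twins.
- **Series.** A Φ_e-series consists of the characters with a given u-core, up to σ. The exception is that twins of weight 0 form two separate series.
- **Hecke algebras.** Up to rescaling generators, H(x) is the Ariki–Koike algebra of G(ℓ,1,n) with q = u and with Q_1, …, Q_ℓ the first gaps of κ on the runners. Characters are labelled by u-quotients. If κ = σκ and n > 0, one takes instead the subalgebra of type G(ℓ,2,n) fixed by T_0 ↦ −T_0.

### 2.2. A symmetric block invariant

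Write [z] for the basis elements of the group ring ℤΓ. The difference of two abaci is an element of ℤΓ. Put

$$M_u(X)=\sum_{\text{moves }z\to z/u\text{ from }X\text{ to }\kappa}[z],\qquad\text{so that}\qquad X-\kappa=(1-[u]^{-1})M_u(X).\tag{1}$$

The image of M_u(X) in ℤ[Γ/⟨v⟩] counts the moves leaving each v-runner. Following [LQ], we call it the *moving vector*. Define

$$X\sim Y\iff X-Y\in(1-[u])(1-[v])\,\mathbb Z\Gamma .$$

A *class* is an equivalence class for this relation. The definition is symmetric in u and v.

**Lemma 2.1.** *The following are equivalent:*

1. *X ∼ Y;*
2. *X and Y have the same u-core and the same moving vector;*
3. *X and Y have the same u-core, and their u-quotients lie in the same block of the Ariki–Koike algebra at x = ζ_m.*

*Proof.* The cores agree exactly when 1 − [u] divides X − Y. In that case X − Y = (1 − [u]^{-1})(M_u(X) − M_u(Y)). The element 1 − [u]^{-1} is not a zero divisor, and the kernel of ℤΓ → ℤ[Γ/⟨v⟩] is generated by 1 − [v]. Hence conditions 1 and 2 are equivalent.

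A move z → z/u removes a box from the quotient. If that box has content c and lies in component j, then z = Q_jq^c. So the moving vector is the multiset of residues at x = ζ_m. By [LM, Theorem 2.11], this multiset determines the block provided that q ≠ 1, or that q = 1 and every Q_j is repeated. If u(ζ_m) = 1, then u = v^k with k ≥ 2, and each specialised Q_j occurs k times. Hence conditions 2 and 3 are equivalent. ∎

### 2.3. Proof of (I) and (II)

Number the runners so that Q_j(ζ_e) = exp(2πij/ℓ). Choose any real ν > 0 with exp(2πiν) = ζ_m/ζ_e. In the normalisation of [We, §2.1], take the Cherednik parameters

$$k=\nu\deg u,\qquad h_j=\nu\deg Q_j .$$

The associated Hecke parameters are exp(2πik) and exp(2πi(h_j + j/ℓ)), which are those at x = ζ_m. Make the same construction with e and m exchanged. Category 𝒪 and the Hecke algebra have the same blocks [GGOR, §5].

If κ = σκ, then h_{j+ℓ/2} = h_j. The Cherednik algebra of G(ℓ,1,n) is then ℤ/2-graded, contains an odd unit, and has the Cherednik algebra of G(ℓ,2,n) as its even part. So category 𝒪 for G(ℓ,2,n) consists of the equivariant objects for the grading involution. This involution acts on labels as σ, and we also call it σ.

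Two blocks exchanged by σ give a single block for G(ℓ,2,n). A stable class with one element gives two simple blocks. The next lemma treats the remaining case; compare [Wa].

**Lemma 2.2.** *A σ-stable class 𝔅 with more than one element gives a single block for G(ℓ,2,n).*

*Proof.* Blocks are connected by moves of a single rim hook [LM, §2]. So there are X ≠ Y in 𝔅 with

$$X-Y=[z]+[z']-[zu^{-k}]-[z'u^{k}],\qquad k>0 .$$

If X and Y were both σ-fixed, we would have z′ = −z and z′u^k = −zu^{-k}. This is impossible by degree. Thus σ moves a simple module, and so it is not inner on the algebra A of the block.

A central element of A ⋊ ⟨σ⟩ of the form aσ is therefore not invertible. Its square lies in the local ring Z(A), so it is nilpotent. Hence A ⋊ ⟨σ⟩ has local centre. ∎

Consequently, the blocks of all the algebras H(ζ_m) partition the unipotent characters as follows. Each part is the set of characters labelled by 𝔅 ∪ σ𝔅 for a class 𝔅, except that a σ-fixed singleton class gives two parts.

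This description is symmetric in e and m. Each part therefore lies in one Φ_e-series and one Φ_m-series, and is a block on both sides. This proves (I) and (II). ∎

## 3. Diagram algebras and level-rank duality

### 3.1. Conventions

Hom(M, N⟨k⟩) denotes maps of degree k, and S = ⟨−1⟩[1]. When a functor commutes with a shift, the commuting isomorphism is part of the data. Isomorphisms of functors are required to respect it.

For a graded quasi-hereditary algebra A, let 𝒟(A) be its bounded graded derived category.

- An *embedding* is a fully faithful triangulated functor that commutes with ⟨1⟩ and takes standard modules to standard modules.
- If A and A′ have the same labels, a *duality* is a triangulated equivalence K: 𝒟(A) → 𝒟(A′) with KS ≅ ⟨1⟩K and KΔ(X) ≅ Δ(X). Its inverse is again a duality.

An autoequivalence that permutes the graded standard modules preserves the t-structure. Indeed, 𝒟^{≤0} is generated under extensions by the Δ(X)⟨j⟩[i] with i ≥ 0.

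Let 𝓛(A) be the additive category of sums of objects S^kL(X), and let 𝓣(A′) be the category of graded tilting modules. A label-preserving equivalence 𝓛(A) → 𝓣(A′) taking S to ⟨1⟩ identifies the Koszul dual of A with the Ringel dual of A′. Suppose that A and A′ are balanced standard Koszul algebras for the same order. Then such an equivalence gives a duality, by composing the Koszul and Ringel equivalences [BGS, ADL, Maz].

### 3.2. Webster's algebras

We recall what we need from [We]. The data are:

- a disjoint union of oriented cycles (loops allowed), whose vertices are called residues;
- a dimension vector β and a real number γ > 0;
- red points ϑ_j ∈ ℝ with residues r_j.

A box of content c in component j has residue r_j + c and *position* ϑ_j + γc. We assume that boxes in different components never share both residue and position. Red points of different residues may coincide, since separating them slightly does not change the Morita class.

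A *loading* is a finite subset of ℝ labelled by residues with multiplicities β. The algebra T is spanned by diagrams joining loadings. They consist of vertical red strands and dotted black strands, each black strand having a ghost at distance γ. There are local relations, and a loading is zero if some black strands lie far to the left of everything else. We keep finitely many loadings, representing all isomorphism classes.

**(W1)** T is spanned by dotted reduced diagrams. It is graded cellular and quasi-hereditary, and its labels are the multipartitions of residue content β. The module Δ(λ) has a basis of *tableaux*. These are residue-preserving bijections from the boxes of λ to a loading, for which the displacement of the boxes is positive and strictly increasing along rows and columns.

Infinitesimal displacements define an idempotent 1_λ, with 1_λΔ(λ) = 1_λL(λ) = ℂ. If 1_μΔ(λ) ≠ 0, then μ ≤ λ. This means that the boxes of μ can be matched with boxes of λ of the same residue lying weakly to their left.

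**(W2)** Let 1_H be the sum of the widely spaced loadings at the far right. Then 1_HT1_H is the cyclotomic KLR algebra R^Λ_β, where Λ_i counts the red points of residue i. Also T = End_{1_HT1_H}(T1_H).

With γ = k and ϑ_j = h_j, the corresponding summand of category 𝒪 is equivalent to T-mod, and KZ corresponds to multiplication by 1_H. The isomorphism with the Hecke algebra comes from identifying polynomial representations. A Jucys–Murphy element on a strand of multiplicative residue r corresponds to r·exp(y), where y is the dot.

**(W3)** T and its standard modules have free graded deformations T̃ and Δ̃(λ) over ℂ[t], with deg t = 2. The sum c_i of the dots on the strands of residue i is central. It acts on Δ̃(λ) as t times the sum of the positions of the i-boxes. This is Webster's deformation, with its parameters specialised to tγ and tϑ_j.

**(W4)** For a cycle of length at least 2, the categories T-mod carry a graded categorical action as β varies. On standard modules, E_i and F_i remove and add i-boxes as in the Fock space.

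**(W5)** Up to graded Morita equivalence, T depends only on the relative order of the possible positions of each residue.

We use three immediate consequences of the presentation.

- For a disconnected quiver, T is graded Morita equivalent to the tensor product over the components, compatibly with relabelling residues.
- Each component C of the support of β gives a grading deg_C. The automorphisms ∏_C s_C^{deg_C}, with s_C ∈ ℂ^×, are called *scalings*.
- The parity of deg_C on a diagram is determined by its two loadings. Indeed, the crossings of odd degree are black–red and black–ghost crossings with prescribed residues, and each reverses the order of one such pair. So scalings with all s_C = ±1 are inner, and the Ext-quiver is bipartite whenever T is Koszul.

### 3.3. Cylinders

Let I, J ⊂ ℝ be nonempty discrete sets stable under translation by 1. The associated *cylinder* is

$$(I\times J)\big/\big((p,r)\sim(p+1,r-1)\big).$$

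The *height* of (p,r) is p + r. Let u advance p to the next element of I, and let v advance r to the next element of J. Orbits of u are *rows* and orbits of v are *columns*. Abaci, cores, moving vectors and classes are defined as in §2, with height in place of degree.

The v-moves are the elementary operations of [JL, LQ] on the u-quotient. The passage from the u-quotient to the v-quotient is Uglov's bijection [U].

For a class 𝔅, define T_u(𝔅) as follows. The residues are the b columns, β is the moving vector, and γ = 1/b. Each row gives a red point, namely the first gap of the u-core in that row. Its position is its height after I has been made equally spaced. The labels of T_u(𝔅) are the elements of 𝔅. Define T_v(𝔅) symmetrically, and write 𝒟_u(𝔅) and 𝒟_v(𝔅) for the derived categories.

By (W2) and (W5), categorical level-rank duality takes the following form.

**Theorem 3.1** ([RSVV, Theorem 7.4], [SVV], [We, §6]). *The algebras T_u(𝔅) and T_v(𝔅) are graded Morita equivalent to balanced standard Koszul algebras. There is a duality 𝒟_u(𝔅) → 𝒟_v(𝔅) that restricts to an equivalence 𝓛 → 𝓣.*

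Two dualities differ by an autoequivalence fixing the standard modules. So every duality between these categories restricts to 𝓛 → 𝓣.

Suppose that I and J are stable under translation by ½. The *half-turn* σ(p,r) = (p + ½, r − ½) preserves height. If σ𝔅 = 𝔅, it acts on both algebras by relabelling residues.

**Theorem B.** *If σ𝔅 = 𝔅, there is a duality 𝒟_u(𝔅) → 𝒟_v(𝔅) whose restriction 𝓛 → 𝓣 commutes with σ up to isomorphism.*

The next two sections prove this.

## 4. Rigidity at large level

**Proposition 4.1.** *Let the quiver be a cycle of length at least 2, and fix β. There is N_0 such that the following hold whenever all Λ_i ≥ N_0.*

*(a) The c_i with β_i > 0 form a basis of the degree 2 part of Z(T).*

*(b) Every graded automorphism φ of T that fixes the graded simple modules is a scaling, up to conjugation by a unit of degree 0.*

*Proof.* Let R = R_β be the KLR algebra and Z its centre. We use the following facts from [KL]. The ring Z consists of the polynomials symmetric in the dots y_{i,1}, …, y_{i,β_i} of each residue i. The algebra R is free over Z and becomes a matrix algebra over Frac Z.

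An ordering w of the support of β gives an idempotent 1_w, in which the strands are grouped by residue in that order. The algebra 1_wR1_w is a tensor product of nilHecke algebras, hence a matrix algebra over Z. Choose a homogeneous rank one idempotent π_w in it.

The kernel of R → R^Λ_β lies in degrees that tend to infinity with N_0. Since R is finitely generated, central elements of degree 2 lift to Z when N_0 is large. As T1_H is a faithful module, this proves (a).

For (b), note that φ fixes the isomorphism class of every graded projective. After conjugation, it therefore fixes all the loadings and all the π_w. Since R is finitely presented, for large N_0 the restrictions of φ^{±1} to R^Λ_β lift to mutually inverse graded automorphisms of R. We denote the lift by φ too.

*Step 1: φ acts on Z by y_{i,a} ↦ t_iy_{i,a} for some scalars t_i.*

Put n = β_i > 0 and let n ≤ N ≤ 2n. Take the loadings in 1_H whose first strand has residue i, and pull that strand left across exactly N red strands of residue i. The ideal of T generated by the resulting loadings is φ-stable.

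By the spanning set in (W1), this ideal meets R^Λ_β in the ideal generated by y_1^N1_{(i,*)}. Here 1_{(i,*)} is the sum of the residue sequences beginning with i. So φ preserves the ideal I_N = Ry_1^N1_{(i,*)}R in all the degrees used below.

The reduced trace Tr: R → Z preserves degrees and commutes with φ. Reducing y_1^N modulo ∏_a(y_1 − y_{i,a}) gives

$$y_1^N=h_{N-n+1}\,y_1^{n-1}+\sum_{k<n-1}z_k\,y_1^k\qquad\text{on }1_{(i,*)} .$$

Here h_k is the complete symmetric polynomial in the y_{i,a}, and each z_k ∈ Z has larger degree than h_{N−n+1}.

If w begins with i, then h_{N−n+1} is a matrix coefficient of y_1^N in 1_wR1_w. It therefore lies in Tr(I_N), and by the display it spans the lowest degree part of Tr(I_N). Hence h_1, …, h_{n+1} are eigenvectors of φ.

The expression of h_{n+1} in the free generators h_1, …, h_n contains each monomial h_1^{n+1−k}h_k. So the eigenvalue of h_k is the k-th power of that of h_1. This proves Step 1.

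*Step 2: t_i = t_j for adjacent i, j in the support.*

Let w = (i,j,…) and w′ = (j,i,…). The ideal 1_wR1_{w′}R1_w of 1_wR1_w is generated by the double crossing of the two groups of strands. Up to sign, this is ∏_{a,a′}(y_{i,a} − y_{j,a′}) or its square. The ideal is φ-stable, which forces t_i = t_j.

After composing with a scaling, we may thus assume that φ is Z-linear.

*Step 3: φ is inner.*

We use the following observation.

(∗) *If A = End_{πAπ}(Aπ) and a graded automorphism φ is the identity on πAπ, then φ is conjugation by a unit of degree 0.*

Indeed, φ acts on Aπ as left multiplication by such a unit d, and then φ(a)d = da for all a.

Put π = Σ_w π_w. Each π_wRπ_{w′} is free of rank one over Z, so φ acts on it by a scalar. Products of generators of these modules are nonzero, so the scalars have the form d_w/d_{w′}. After conjugation, φ is the identity on πRπ.

Consider a point of Spec Z at which at most one pair of coordinates coincide, and a simple R-module with that central character. Adjacent strands with distinct dot eigenvalues can be exchanged by an invertible intertwiner. We can therefore group the strands by residue without exchanging the exceptional pair. So some 1_w, and hence π, acts nontrivially on the module.

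It follows that R/RπR is supported in codimension at least 2. The map R → End_{πRπ}(Rπ) is thus an isomorphism in codimension 1. Both sides are reflexive over Z, so it is an isomorphism.

By (∗), φ is inner on R, and hence on 1_HT1_H. Conjugate so that it is the identity there, and apply (∗) again using (W2). ∎

## 5. Proof of Theorem B

Adding rows makes T_u rigid, and adding columns makes T_v rigid. We will embed both enlarged categories in a single category and compare their involutions there.

### 5.1. Two embeddings

**Lemma 5.1.** *Enlarge J by finitely many rows, and extend each X ∈ 𝔅 by filling the new rows exactly below height L. Let 𝔅⁺ be the class containing the extended abaci. For large L, this extension is induced by an embedding j: 𝒟_u(𝔅) → 𝒟_u(𝔅⁺). The right adjoint j\* is exact. Both functors commute with σ if the data are σ-stable.*

*Proof.* Write T = T_u(𝔅) and T⁺ = T_u(𝔅⁺). For large L, the new red points lie to the right of all the loadings of T. Let 1_T ∈ T⁺ be the sum of those loadings.

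A tableau with such a loading has no box in a new component. So adding the new red strands gives a homomorphism T → 1_TT⁺1_T that is a bijection on cellular bases. Moreover, multiplication by 1_T takes Δ(X) and ∇(X) to the modules with the same label if X ∈ 𝔅, and to zero otherwise.

Let j be the derived left adjoint of this functor. It is fully faithful. By adjunction, RHom(jΔ(X), ∇(Y)) is ℂ for X = Y and zero otherwise. Hence jΔ(X) ≅ Δ(X). All of this is compatible with relabelling. ∎

The next lemma is a version of Scopes's runner swap.

**Lemma 5.2.** *Fix two distinct adjacent columns. Let 𝔖 ⊂ 𝔅 consist of abaci admitting no u-move from the second column to the first. Then exchanging the columns is induced by an embedding of the subcategory of 𝒟_u(𝔅) generated by the Δ(X)⟨k⟩ with X ∈ 𝔖.*

*Proof.* The relevant functor E_i kills these standard modules. The number k of addable i-boxes is determined by 𝔅. On objects killed by E_i, the derived equivalence of [CR, Theorem 6.4] is F_i^{(k)} up to shift. By (W4), this graded functor takes Δ(X) to the standard module with all k boxes added. Adding them exchanges the two columns. ∎

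### 5.2. Linked pairs

Call (X,Y) *linked* if RHom(Δ(X), Δ(Y)), summed over all degrees, is two-dimensional with basis

$$f:\Delta(X)\to\Delta(Y)\langle1\rangle,\qquad g:\Delta(X)\to S\Delta(Y).$$

Then X < Y, and there are no morphisms in the other direction. Embeddings preserve linked pairs. Dualities preserve them too, and exchange the roles of f and g.

The next lemma will remove the ambiguity left by scalings. Part (b) is suggested by the relation between centres and deformations of Koszul dual algebras [BLPPW]. For ξ = Σξ_ic_i, let ξ(X) be the sum, over the boxes of X, of the position multiplied by ξ_{residue}.

**Lemma 5.3.** *(a) For a linked pair, ξ acts as zero on cone(g) if and only if ξ(X) = ξ(Y). In particular, ω = Σc_i acts nontrivially on cone(g).*

*(b) There is a natural transformation η: id → S², commuting with S, that is nonzero on cone(f) for every linked pair. If σ acts on T, then η is σ-invariant.*

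*Proof.* (a) By degrees, the minimal free ℂ[t]-complex representing RHom(Δ̃(X), Δ̃(Y)) is ℂ[t]f → ℂ[t]g, with f ↦ ctg for a scalar c. Since X < Y, we have ω(X) ≠ ω(Y). By (W3) the cohomology is then torsion, so c ≠ 0.

Thus Hom(Δ̃(X), Δ̃(Y)) = 0 and Ext¹(Δ̃(X), Δ̃(Y)) = ℂ[t]/(t). Let P̃ be the nonsplit extension. Its reduction modulo t is P = cone(g)[−1], and

$$\operatorname{End}(\tilde P)=\{(a,a')\in\mathbb C[t]^2:\ a\equiv a'\bmod t\}.$$

The element ξ acts as t(ξ(X), ξ(Y)). It vanishes on P exactly when it is divisible by t in End(P̃), that is, when ξ(X) = ξ(Y).

(b) The complex of bimodules $T\otimes^L_{\tilde T}T$ has two cohomology groups, both shifts of T. Its connecting morphism is a Hochschild class. This gives η, together with triangles

$$N\langle-2\rangle[1]\to T\otimes^L_{\tilde T}N\to N\xrightarrow{\ \eta_N\ }S^2N .$$

The class is σ-invariant because σ lifts to T̃ and fixes t. If N ≠ 0 and η_N = 0, the triangle splits, and adjunction gives Ext¹_{T̃}(N,N) ≠ 0. We show that this Ext group vanishes for N = cone(f).

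The module Q = P̃ ⊕ Δ̃(Y) has no higher self-extensions, and the thick subcategory it generates contains N. Composition with f identifies the one-dimensional spaces RHom_T(P, Δ(X)) and RHom_T(P, Δ(Y)). Hence RHom_T(P,N) = 0, while RHom_T(Δ(Y),N) is one-dimensional.

So N corresponds to the simple End(Q)-module at the vertex Y. We have End(Δ̃(Y)) = ℂ[t], and t factors through P̃. There is therefore no loop at this vertex, and the simple module has no self-extension. ∎

### 5.3. Recognising the involution

Let 𝔅 be σ-stable, with moving vector β and b columns. Apply Lemma 5.1 with an integer L and a set J_1 of new rows stable under translation by ½.

The residue of the red point of a new row r does not depend on L. Each residue occurs for an interval of values of r. We can therefore choose J_1 as follows.

- Each residue occurs at least N_0 + |β| + 4 times among the new red points.
- Two new rows r and r + ε have red points of the same residue, at distance ε.
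- Apart from this pair and its σ-image, any two rows are at distance greater than (b+1)ε in ℝ/ℤ.

The class 𝔅⁺ still has moving vector β, so Proposition 4.1 applies to T_u(𝔅⁺).

**Lemma 5.4.** *If all β_i > 0, then 𝔅⁺ contains a linked pair with ξ(X) − ξ(Y) = εΣ_iξ_i for all ξ.*

*Proof.* Put the one-row partition (b) in row r + ε to define X, and in row r to define Y. This uses one box of each residue. Put the remaining boxes singly in other new rows, in the same way for X and Y, avoiding the σ-image of the pair.

Suppose X ≤ μ ≤ Y. Then μ has the same single boxes. It also has exactly one box of each content 0, …, b−1 in the two close rows taken together. Only one of these rows has a box of content 0, so μ is X or Y.

A tableau of shape Y on the loading of X has total displacement bε, up to infinitesimals. It is therefore unique. Its diagram has one crossing of nonzero degree, between the corner strand and a red strand, and so has degree 1.

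Simple modules have self-dual graded characters, so 1_XL(Y) = 0. Hence L(X) occurs in Δ(Y) exactly once, in degree 1. The subquotient category for the interval {X,Y} is thus the principal block of category 𝒪 for 𝔰𝔩_2. Its two standard modules form a linked pair, and Ext groups between standard modules can be computed in this subquotient. The formula for ξ is immediate. ∎

**Proposition 5.5.** *Let τ be a triangulated autoequivalence of 𝒟_u(𝔅⁺) commuting with ⟨1⟩, such that τ² ≅ id and τΔ(X) ≅ Δ(σX). Suppose there is a τ-invariant natural transformation ξ: id → ⟨2⟩, commuting with ⟨1⟩, that is nonzero on cone(g) for every linked pair. Then, after conjugation by a scaling, τ ≅ σ on graded modules.*

*Proof.* The functor σ^{-1}τ preserves graded modules and fixes the simple ones. It is therefore induced by a graded automorphism. By Proposition 4.1 we may take this to be a scaling (s_C). Up to inner automorphisms, it is determined by the numbers t_C = s_C². By the same proposition, ξ = Σξ_ic_i.

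Suppose that all β_i > 0, so that there is a single number t_C. Lemmas 5.3(a) and 5.4 give Σξ_i ≠ 0. Since σ permutes the c_i, it preserves this sum. The invariance of ξ under τ then forces t_C = 1.

Otherwise, the components of the support are proper arcs of the cycle, and the half-turn permutes them freely. The relation τ² ≅ id gives t_Ct_{σC} = 1. Conjugating by a scaling supported on one component of each pair makes all t_C equal to 1. ∎

### 5.4. A common enlargement

Choose new rows J_1 as in §5.3, and choose new columns I_1 in the same way with u and v exchanged. For a large integer L, we obtain a class 𝔅^r on I × (J ∪ J_1) and a class 𝔅^c on (I ∪ I_1) × J. Lemma 5.1 gives embeddings

$$j_r:\mathcal D_u(\mathfrak B)\to\mathcal D_u(\mathfrak B^r),\qquad j_c:\mathcal D_v(\mathfrak B)\to\mathcal D_v(\mathfrak B^c).$$

Every Y ∈ 𝔅^c differs from its v-core by a number of moves independent of L. So, for large L, every bead of Y in an old column is lower than every gap in a new column.

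Choose an integer D ≫ L. Given Y ∈ 𝔅^c, first add the rows J_1, filled below height D. Then slide the new columns from I_1 to I_1 + (D − L), carrying their beads with them. The result is an abacus on (I ∪ I_1) × (J ∪ J_1).

Throughout the slide, in each row, every bead in an old column is lower than every gap in a new column. In the old rows this follows from the choice of L. In the new rows, those beads are below height D and those gaps are not.

Each passage of a new column across an old one therefore satisfies the hypothesis of Lemma 5.2. Together with Lemma 5.1, this gives an embedding 𝒟_u(𝔅^c) → 𝒟_u(𝔄) for some class 𝔄.

An abacus X ∈ 𝔅 is sent to the following abacus:

| | old columns | new columns |
|---|---|---|
| **old rows** | X | filled below D |
| **new rows** | filled below D | filled below 2D − L |

This table is symmetric in rows and columns. The symmetric construction therefore gives an embedding 𝒟_v(𝔅^r) → 𝒟_v(𝔄) for the *same* class 𝔄, with the same effect on labels from 𝔅. Both maps of labels commute with σ, so σ𝔄 = 𝔄.

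Inserting arbitrary dualities from Theorem 3.1, we obtain fully faithful functors

$$\Phi_r:\mathcal D_u(\mathfrak B^r)\to\mathcal D_v(\mathfrak B^r)\to\mathcal D_v(\mathfrak A)\to\mathcal D_u(\mathfrak A),$$

$$\Phi_c:\mathcal D_v(\mathfrak B^c)\to\mathcal D_u(\mathfrak B^c)\to\mathcal D_u(\mathfrak A).$$

Both take standard modules to standard modules. The first commutes with ⟨1⟩, and the second takes ⟨1⟩ to S. Their images are σ-stable. So the involution σ of 𝒟_u(𝔄) pulls back to involutions τ_r and τ_c.

Now apply Lemma 5.3 in 𝒟_u(𝔄). The pullback of ω satisfies the hypothesis of Proposition 5.5 for τ_r. The pullback of η satisfies it for τ_c, because Φ_c takes cone(g) to cone(f). After precomposing Φ_r and Φ_c with scalings, we may thus assume that τ_r and τ_c agree with σ on graded modules.

The functors Φ_rj_r and Φ_cj_c have the same image. Hence

$$K=(\Phi_cj_c)^{-1}\,\Phi_rj_r:\ \mathcal D_u(\mathfrak B)\to\mathcal D_v(\mathfrak B)$$

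is a duality. It intertwines the restrictions τ_r⁰ and τ_c⁰ of τ_r and τ_c.

These restrictions also agree with σ on modules. Indeed, adjunction gives τ⁰j\* ≅ j\*τ, and every module M is functorially j\* of the module H⁰(jM).

Tilting objects are modules, so τ_c⁰ ≅ σ on 𝓣. By Koszulity, the morphisms of 𝓛 are generated by extensions of simple modules. The action of a triangulated functor on these is determined by its action on short exact sequences. So τ_r⁰ ≅ σ on 𝓛. This proves Theorem B. ∎

## 6. Proof of (III)

Return to a class 𝔅 of abaci on Γ, and put B = ⟨u,v⟩. The kernel of ℤ² → B is generated by a vector (b, −a) with a, b > 0. So each coset of B is a cylinder, with I = (1/b)ℤ and J = (1/a)ℤ. Height is an increasing affine function of degree.

The class 𝔅 is the product of classes on these cylinders. The cosets also index the components of the residue quiver. By (W2), the block of category 𝒪 for G(ℓ,1,n) attached to 𝔅 is therefore A_u-mod, where A_u is the tensor product of the algebras T_u over the cosets. Define A_v likewise.

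The highest weight orders can be taken to be the same. Let c_u(X) be the sum of the degrees of the terms of M_u(X), and define c_v similarly. These functions refine the two orders. Applying [z] ↦ (deg z)² to (1) shows that, for X, Y ∈ 𝔅,

$$(\deg u)\,(c_u(X)-c_u(Y))=(\deg v)\,(c_v(X)-c_v(Y)).$$

The Ringel dual of a tensor product is the tensor product of the Ringel duals. The Ext-algebra is the tensor product with Koszul signs. These signs can be removed because the quivers are bipartite. For two factors, use

$$\alpha\otimes\alpha'\longmapsto(-1)^{\deg(\alpha)\,p(\alpha')}\,\alpha\otimes\alpha',\tag{2}$$

where p(α′) is the parity of the left vertex of α′. Theorem 3.1 now gives an equivalence 𝓛(A_u) → 𝓣(A_v), and §3.1 gives a duality.

In types A and ²A, and whenever σ𝔅 ≠ 𝔅, the blocks 𝒪_𝔟 and 𝒪_𝔠 are equivalent to A_u-mod and A_v-mod by §2.3. So we are done in these cases. Singleton classes are trivial.

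It remains to treat σ𝔅 = 𝔅 with |𝔅| > 1. Both cores are then σ-stable, and both blocks are categories of equivariant objects.

The involution of §2.3 negates the Jucys–Murphy elements. By (W2), it acts on 1_HT1_H by relabelling residues. Since KZ is fully faithful on projectives, it acts on the whole block by relabelling. We claim that 𝓛(A_u) → 𝓣(A_v) can be chosen to commute with σ.

- **Suppose −1 ∉ B.** Then σ pairs off the cosets. Choose a duality on one coset of each pair and transport it to the other. On both sides σ exchanges two tensor factors. The map (2) takes the signed flip to the ordinary flip, up to conjugation by the diagonal unit with entries (−1)^{p(X)p(Y)}.
- **Suppose −1 ∈ B.** Then a and b are even, and σ is the half-turn of each cylinder. Use Theorem B on each factor. The involution changes each parity function by a constant, so it commutes with (2) up to an inner automorphism.

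This proves the claim. On a block, two coherent choices of an isomorphism σ² ≅ id differ by an invariant central unit. Such a unit has an invariant square root, so the two choices define isomorphic ℤ/2-actions. Our equivalence therefore passes to equivariant objects.

In characteristic zero, Hom and Ext between equivariant objects are the invariants in the original Hom and Ext. The simple, standard and tilting objects of the equivariant category are the summands of those induced from the original category. Hence 𝒪_𝔟 and 𝒪_𝔠 are balanced standard Koszul, and we obtain an equivalence 𝓛(𝒪_𝔟) → 𝓣(𝒪_𝔠).

This equivalence preserves the underlying orbit {X, σX} of every label, and hence preserves the order. Label the twins so that they correspond. Then §3.1 gives the duality required in Theorem A. ∎
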